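# Approach to equilibrium for the two dimensional stochastic NLS in the massive phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Wick ordered defocusing cubic nonlinear Schrödinger equation on a two dimensional torus, coupled to a heat reservoir. We prove that it relaxes exponentially to its Gibbs measure, at a rate *uniform* in both the ultraviolet cutoff and the volume, if and only if the two point function decays exponentially. The coupling constant is arbitrary and the Hamiltonian is not convex. The main step is a uniform logarithmic Sobolev inequality for the complex $\varphi^4_2$ field throughout its massive phase.

**Table of Contents**

1. Introduction
2. Lattice formulation and the Theorem
3. The coarse field and convexity on average
4. Monotone representation and a local coding
5. From the coding to strong mixing
6. Exponential approach to equilibrium
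7. The limit $\varepsilon\to0$
8. Appendix: Standard estimates

## 1. Introduction

The defocusing cubic nonlinear Schrödinger equation is the classical field description of a Bose gas. On a two dimensional torus its Hamiltonian is

$$H(u)=\int\Big(\frac12|\nabla u|^2+\frac m2|u|^2+\frac\lambda4:|u|^4:\Big),\qquad \lambda>0,\ m\in\mathbb R. \tag{1.1}$$

Wick ordering is needed for the Gibbs measure $\mu\sim e^{-H}$, the complex $\varphi^4_2$ field, to exist [GJ]. Bourgain [Bo] showed that the Hamiltonian flow preserves $\mu$. To ask how equilibrium is reached, one couples the field to a reservoir at unit temperature with friction $\nu>0$:

$$du+(\nu+i)\big(-\Delta u+mu+\lambda:|u|^2u:\big)dt=\sqrt{2\nu}\,dW. \tag{1.2}$$

Here $dW$ is complex space-time white noise.

Lebowitz, Mounaix and Wang [LMW] studied this equation without Wick ordering. They obtained a spectral gap, uniform in a frequency truncation, for the dynamics confined to a region where $H$ is convex. They pointed out that Wick ordering destroys convexity, and left the renormalized equation in $d=2$ open.

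On a large torus there is also a physical obstruction. As $m$ decreases, the field is expected to undergo a Berezinskii–Kosterlitz–Thouless transition. Beyond it correlations decay as a power, and no rate can be uniform in the volume.

We prove that slow decay of correlations is the *only* obstruction. Whenever the two point function decays exponentially, (1.2) relaxes at a rate independent of the cutoff and of the volume. The precise statement is in sect. 2.

The proof has three parts. In sect. 3 we introduce a bounded, noisy observation $\xi$ of the local averages of $u$, and show that the dynamics conditioned on $\xi$ is contractive. In sect. 4 we use the decay of correlations to write $\xi$ as an almost local function of independent variables. In sect. 5 an entropy iteration turns this representation into mixing under arbitrary boundary conditions. These are combined in sect. 6, and sect. 7 concerns the continuum limit.

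## 2. Lattice formulation and the Theorem

Let $L\in\mathbb N$, let $\varepsilon$ be a negative power of $2$, and let $u$ be a complex field on $(\varepsilon\mathbb Z/L\mathbb Z)^2$. We write $\int$ for $\varepsilon^2\sum$, and $\nabla,\Delta$ for the lattice gradient and Laplacian. Let $c_\varepsilon=(1-\Delta)^{-1}(0,0)$ on $\varepsilon\mathbb Z^2$. The regularized Hamiltonian is

$$H(u)=\int\Big(\frac12|\nabla u|^2+\frac12(m-4\lambda c_\varepsilon)|u|^2+\frac\lambda4|u|^4\Big), \tag{2.1}$$

and $\mu$ is the probability measure proportional to $e^{-H}$. We identify $\mathbb C$ with $\mathbb R^2$ and write $\partial f$ for the gradient of a function $f(u)$ in the real Hilbert space $L^2$. Equation (1.2) becomes

$$du=-(\nu+i)\,\partial H\,dt+\sqrt{2\nu}\,dW. \tag{2.2}$$

Let $P_t$ be its semi-group, which is not self-adjoint, and let $\Pi_0f=\int f\,d\mu$.

Divide space into unit squares $Q$, called *cells*, and put $u_Q=\int_Qu$. Distances between cells are taken in the maximum norm. For a square $D$ made of cells, $E^0_D$ is the Gibbs expectation with $u=0$ outside $D$. We call $(\lambda,m)$ *massive* if there are $C_0,m_0>0$ such that, for all $D$ and all $Q,Q'\subset D$,

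$$\limsup_{\varepsilon\to0}E^0_D[u_Q\cdot u_{Q'}]\le C_0e^{-m_0|Q-Q'|}. \tag{2.3}$$

By Ginibre's inequality the left side is nonnegative, increasing in $D$ and decreasing in $m$. So (2.3) says that the infinite volume two point function decays exponentially. For each $\lambda$ it holds on a half line of values of $m$, which by the cluster expansion [GJ] is not empty.

**Theorem.** *For $\lambda>0$ and $m\in\mathbb R$ the following are equivalent.*

*(i) $(\lambda,m)$ is massive.*

*(ii) There is $c>0$ such that for every $L$, all $\varepsilon\le\varepsilon_0(L)$ and all smooth $f$,*
$$\operatorname{Ent}_\mu(f^2)\le\frac2c\int\|\partial f\|^2d\mu. \tag{2.4}$$

*(iii) There is $c>0$ such that for every $L$, all $\varepsilon\le\varepsilon_0(L)$ and all $\nu>0$,*
$$\|P_t-\Pi_0\|_{L^2(\mu)\to L^2(\mu)}\le e^{-c\nu t},\qquad t\ge0. \tag{2.5}$$

Let $S(\cdot|\cdot)$ denote relative entropy.

**Corollary.** *In the massive phase, the law $\mu_t$ of any solution of (2.2) satisfies*
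$$S(\mu_t|\mu)\le e^{-2c\nu t}S(\mu_0|\mu),$$
*with $c$ and $\varepsilon$ as in (ii).*

The closest earlier result is that of Bauerschmidt and Dagallier [BD]. They proved (2.4) for the *real* $\varphi^4_2$ and $\varphi^4_3$ fields whenever the susceptibility is bounded. Their proof rests on the inequality of Ding, Song and Sun [DSS], which, like its extension [ABBD], concerns one-component spins. It bounds correlations in an arbitrary external field by those in zero field. We use no such bound. For several components, [BB] treats lattice spins at sufficiently high temperature.

The one dimensional stochastic NLS and its Gibbs measure are studied in [CFL, LLT]. Well-posedness and ergodicity of (1.2) on a fixed torus are studied in [T, CCL]. To our knowledge, the Theorem is the first volume-uniform relaxation result that covers the whole massive phase of a continuum field with a continuous symmetry.

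## 3. The coarse field and convexity on average

Dilate all lengths by a factor $\ell=2^k$. Since $c_\varepsilon-c_{\ell\varepsilon}=O(\log\ell)$, this replaces $\lambda$ by $\lambda\ell^{-2}$, and $m$ by a number of size $O(\ell^{-2}\log\ell)$, which may depend on $\varepsilon$. Statements (i)–(iii) are unaffected, except for their constants. So we may assume that $\lambda$ is as small as we please and that $|m|\le\sqrt\lambda$. The correlation length is then very large in the new units.

Constants $C,c$ never depend on $\varepsilon$ or $L$. Once $\lambda$ has been fixed in Lemma 3, they may depend on it.

Let $\mathbb D$ be the disc of radius $1/\lambda$. Given $u$, draw independent variables $\xi_Q\in\mathbb D$ with densities $p(\xi_Q|u_Q)$, where

$$p(\xi|a)=\exp\big(\xi\cdot a-\tfrac12|\xi|^2-A(a)\big) \tag{3.1}$$

and $A$ normalizes. The gradient and Hessian of $A$ are the mean and covariance of a truncated Gaussian. Hence $|A'|\le1/\lambda$ and $0\le A''\le1$, and $A''(a)\ge c$ for $a\in\mathbb D$, with $c$ absolute.

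Let $\pi$ be the law of $\xi$. Given $\xi$, the field has the Gibbs law $\mu^\xi$ with Hamiltonian

$$H_\xi(u)=H(u)+\sum_Q\big(A(u_Q)-\xi_Q\cdot u_Q\big). \tag{3.2}$$

A *domain* $D$ is either the torus, or a square of cells outside which $u$ is frozen at values of modulus at most $\varepsilon^{-2}$. The corresponding measure is $\mu_D^\xi$. A cell is *interior* if its distance to the complement of $D$ is at least $5$. We write $\|\cdot\|_Q$ for the norm of $L^2(Q)$.

**Proposition 1.** *For small $\lambda$ the following hold uniformly in $\xi$ and in the domains.*

*(a) On the torus, $\operatorname{Ent}_{\mu^\xi}(f^2)\le C\int\|\partial f\|^2d\mu^\xi$.*

*(b) For interior $Q$, $\int|u_Q|^4d\mu_D^\xi\le C$. Let $\mathcal U$ be a set of cells, interior to both $D$ and $D'$, on which $\xi=\xi'$. Then $\mu_D^\xi$ and $\mu_{D'}^{\xi'}$ have a coupling with*
$$E\|u-u'\|_Q^2\le Ce^{-c\,d(Q,\mathcal U^c)},\qquad Q\in\mathcal U.$$

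The proof uses the reversible dynamics

$$du=-\partial H_\xi\,dt+\sqrt2\,dW\qquad\text{in }D. \tag{3.3}$$

We follow the decomposition of [DD] and the weighted energy method of [MW]. Related bounds on the linearized flow appear in [KT, DHYZ].

Let $Z$ solve $dZ=(\Delta-1)Z\,dt+\sqrt2\,dW$ on the torus, started from its stationary law independently of $u(0)$. Each component of $Z$ has variance $c_\varepsilon+O(1)$, and we absorb the difference in $m$. Let $Z^{:k:}$ be the Wick powers, and $Z_\sigma=e^{\sigma^2\Delta}Z$.

Let $Q^*$ be the union of $Q$ and its eight neighbors. Let $[X]_Q$ be the least constant such that

$$\Big|\int X\psi\Big|\le[X]_Q\big(\delta\|\nabla\psi\|_{L^1}+\delta^{-1}\|\psi\|_{L^1}\big) \tag{3.4}$$

for all $0<\delta\le1$ and all $\psi$ supported inside $Q^*$. The variables

$$\mathcal Z_Q=1+\sum_{k\le3}[Z^{:k:}]_Q+\sup_{\sigma\le1\text{ dyadic}}\sigma^{-1/16}\sum_{k\le2}[Z^{:k:}-Z_\sigma^{:k:}]_Q \tag{3.5}$$

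have moments of all orders, bounded uniformly in $\varepsilon$, $L$ and time; see the Appendix.

**Lemma 1.** *Let $w=u-Z$, and let $Q$ be at distance at least $2$ from the complement of $D$. For every initial datum and $\tau\ge1$,*
$$E\int_0^\tau t^2\big(\|w\|^2_{H^1(Q^*)}+\lambda\|w\|_Q^4\big)dt\le C_\tau\lambda^{-5/3},\qquad E\|w(1)\|_Q^4\le C(\lambda), \tag{3.6}$$
*where $C_\tau$ does not depend on $\lambda$.*

*Proof.* In $D$,
$$\partial_tw=\Delta w-\lambda|w|^2w-\lambda\mathcal N+(1-m)Z-mw-f.$$
Here $|f|\le2/\lambda$ is the force coming from the sum in (3.2). The term $\mathcal N$ is a sum of products of a component of $Z^{:k:}$, $1\le k\le3$, with a monomial of degree $3-k$ in $w$.

Let $z_Q$ be the center of $Q$. Put $\zeta=\min(1,\operatorname{dist}(z,D^c))$ and $\kappa=\zeta^8e^{-|z-z_Q|}$. Neighboring values of $\kappa$ in $D$ are comparable, and $|\nabla\kappa|\le C\kappa/\zeta$. We test the equation with $\kappa w$.

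The Laplacian contributes at most $-c\int\kappa|\nabla w|^2+C\int\kappa\zeta^{-2}|w|^2$ and a boundary term. The latter is at most $C\varepsilon^8\sum e^{-|z-z_Q|}(\varepsilon^{-4}+|Z_z|^2)$, summed over the sites adjacent to $D$. It has bounded moments.

A partition of unity splits the term with $\mathcal N$ into pieces $\int X\psi$, with $\psi$ supported in some $Q'^*$. Put $e_{Q'}=e^{-|Q'-Q|}$ and
$$\mathcal E=e_{Q'}+\int_{Q'^*\cap D}\kappa(|\nabla w|^2+|w|^4).$$
The inequalities of Hölder and Young give $\|\nabla\psi\|_1\le C\mathcal E$ and $\|\psi\|_1\le Ce_{Q'}^{1/4}\mathcal E^{3/4}$. Taking $\delta=\delta_0/\mathcal Z_{Q'}$ in (3.4), we bound the piece by $C\delta_0\mathcal E+C(\delta_0)\mathcal Z_{Q'}^8e_{Q'}$. We fix $\delta_0$ small.

The term $\int\kappa Z\cdot w$ is bounded by (3.4) with $\delta=1$. It and the remaining terms are then absorbed by Young's inequality. The worst power of $\lambda$ comes from
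$$\frac2\lambda\int\kappa|w|\le\frac\lambda{10}\int\kappa|w|^4+C\lambda^{-5/3}.$$
Thus $Y=\int\kappa|w|^2$ satisfies

$$Y'+c\int\kappa|\nabla w|^2+c\lambda Y^2\le\lambda^{-5/3}\mathcal R(t), \tag{3.7}$$

where $\mathcal R\ge1$ depends only on $Z$ and has moments bounded independently of $\lambda$. Multiply by $t^2$, use $2tY\le\frac c2\lambda t^2Y^2+C/\lambda$, and integrate. This gives (3.6). $\square$

The Hessian of the Wick ordered quartic term is $\lambda B(u)$, where $B(u)=|u|^2+2u\otimes u-4c_\varepsilon$. Its pointwise lower bound diverges as $\varepsilon\to0$. As a quadratic form it does much better, by a variant of Nelson's argument [GJ].

**Lemma 2.** *Let $N_Q=2+\mathcal Z_Q+\|w\|_{H^1(Q^*)}$. For $V$ supported inside $Q^*$,*
$$\langle V,B(Z+w)V\rangle\ge-\|\nabla V\|^2-C\log N_Q\,\|V\|^2.$$

*Proof.* Expand $B(Z+w)$ in Wick powers and replace $Z$ by $Z_\sigma$. The resulting matrix is at least $-4\operatorname{Var}Z_\sigma\ge-C\log(2/\sigma)$.

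The error is linear in $Z^{:2:}-Z_\sigma^{:2:}$ and in $(Z-Z_\sigma)\otimes w$. By (3.4) with $\delta=1$ and the embedding $H^1\subset L^4$, its quadratic form is at most $C\sigma^{1/16}N_Q^2\|V\|_{H^1}^2$. Choose the largest dyadic $\sigma\le1$ with $C\sigma^{1/16}N_Q^2\le1$. $\square$

Now let $u,u'$ solve (3.3) with the same noise, for $(D,\xi)$ and $(D',\xi')$ as in Proposition 1(b). Put $v=u-u'$. Let $\partial\mathcal U$ be the set of cells of $\mathcal U$ within distance $3$ of $\mathcal U^c$.

**Lemma 3.** *There are $\gamma,\theta>0$ and $\tau\ge1$, with $\theta\sum_{n\in\mathbb Z^2}e^{-\gamma|n|}\le\frac12$, such that the following holds for small $\lambda$. For each $Q_0\in\mathcal U\setminus\partial\mathcal U$ there is a random variable $\Theta$ with $E[\Theta^2\,|\,u(0),u'(0)]\le\theta^2$ and*

$$\|v(\tau)\|_{Q_0}^2\le\Theta\sum_{Q\in\mathcal U}e^{-2\gamma|Q-Q_0|}\|v(0)\|_Q^2+C\Theta\sum_{Q\in\partial\mathcal U}e^{-2\gamma|Q-Q_0|}\int_0^\tau\|v\|_Q^2\,dt. \tag{3.8}$$

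*On the torus, (3.8) holds without its last term for every solution $v$ of the linearized equation. With $\theta$ replaced by a constant, this remains true at all times $t\le\tau$, and also when $H_\xi$ is replaced by $H$.*

*Proof.* On $\mathcal U$,
$$\partial_tv=\Delta v-mv-\lambda\bar Bv-\sum_Q(\bar A''_Qv_Q)1_Q,$$
where the bars denote averages along the segment from $u'$ to $u$. Let $N_Q$ include the norms of both $w$ and $w'$. Call $Q$ *bad* at time $t$ if $u_Q$ or $u'_Q$ lies outside $\mathbb D$.

On a cell that is not bad, $\bar A''_Q\ge c$. Combine this with the Poincaré inequality on each cell, and apply Lemma 2 with a quadratic partition of unity. For $V$ supported in $\mathcal U$ we obtain

$$\|\nabla V\|^2+m\|V\|^2+\lambda\langle V,\bar BV\rangle+\sum_QV_Q\cdot\bar A''_QV_Q\ge\sum_Q(c_0-K_Q)\|V\|_Q^2. \tag{3.9}$$

Here $c_0>0$ is absolute and
$$K_Q=c_01_{\{Q\text{ bad}\}}+|m|+C\lambda\sum_{Q'\subset Q^*}\log N_{Q'}.$$

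Let $\chi$ be a Lipschitz cutoff that vanishes near $\mathcal U^c$ and equals $1$ on a neighborhood of $\mathcal U\setminus\partial\mathcal U$. We use a time dependent weight, as in [HL]:
$$V=\chi\,e^{-\gamma(1+t/\tau)|z-z_{Q_0}|}\,v.$$
Commuting the weight with $\Delta$ and with the cell averages costs $C\gamma\|V\|^2$, plus terms on $\partial\mathcal U$. Fix $\gamma$ small compared with $c_0$. Then (3.9) gives
$$\frac d{dt}\|V\|^2\le\big(-c_0+2k(t)\big)\|V\|^2+C\sum_{Q\in\partial\mathcal U}e^{-2\gamma|Q-Q_0|}\|v\|_Q^2,$$
$$k(t)=\sup_{Q\in\mathcal U}\Big(K_Q-\frac\gamma\tau|Q-Q_0|\Big)_+.$$
This is (3.8) with $\Theta=C\exp(-c_0\tau+2\int_0^\tau k)$. Fix $\tau$ large. It remains to show that $E\exp(4\int_0^\tau k)\le2$ for small $\lambda$, uniformly in the initial data.

For small $\lambda$ we have
$$k\le c_01_{\mathcal B(t)}+|m|+C\lambda\log N_*,\qquad N_*=\sum_Qe^{-|Q-Q_0|}N_Q,$$
where $\mathcal B(t)$ is the event that some cell within distance $c_0\tau/\gamma$ of $Q_0$ is bad.

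By (3.6), $\int_0^\tau t^2P(|w_Q|>1/(2\lambda))\,dt\le C_\tau\lambda^{4/3}$. So the bounded variable $\int_0^\tau1_{\mathcal B(t)}dt$ tends to $0$ in probability as $\lambda\to0$. By Jensen's inequality and (3.6),
$$E\exp\Big(C\lambda\int_0^\tau\log N_*\,dt\Big)\le e^{C_\tau\lambda}\Big(\frac1\tau E\int_0^\tau tN_*\,dt\Big)^{C\lambda\tau}\le e^{C_\tau\lambda}\big(C_\tau\lambda^{-5/6}\big)^{C\lambda\tau}\longrightarrow1.$$
The Cauchy–Schwarz inequality concludes the argument.

For the linearized equation take $u'=u$ and $\chi=1$. For the dynamics of $H$, Lemma 1 holds with $f=0$, and we regard every cell as bad. $\square$

*Proof of Proposition 1.* (b) Start $u$ and $u'$ from their invariant measures. The fourth moment bound follows from (3.6) at time $1$. Restarting $Z$ at time $t-1$ shows also that $E\|v(t)\|_Q^4\le C$ for $t\ge1$ and $Q\in\mathcal U$. Put
$$M_n=\max_{Q\in\mathcal U}e^{\gamma d(Q,\mathcal U^c)}E\|v(n\tau)\|_Q^2.$$
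Then $M_1<\infty$. The Markov property and (3.8) give $M_{n+1}\le\frac12M_n+C$. Take $n$ large.

(a) Let $T_t$ be the semi-group of (3.3) on the torus, and let $I(g)=\int\|\partial g\|^2g^{-1}d\mu^\xi$. We have $\partial T_\tau g=E[J^*\partial g(u(\tau))]$, where $J$ is the linearized flow. By Cauchy–Schwarz, in the stationary process,
$$I(T_\tau g)\le E\,\frac{\|J^*\partial g(u(\tau))\|^2}{g(u(\tau))}.$$
The Hessian is symmetric, so $J^*$ is the linearized flow along the time-reversed path. Given $u(\tau)$, that path again solves (3.3).

Apply Lemma 3 to it and sum over $Q_0$. This gives $I(T_\tau g)\le\frac12I(g)$, and similarly $I(T_tg)\le CI(g)$ for $t\le\tau$. Hence $\operatorname{Ent}_{\mu^\xi}g=\int_0^\infty I(T_tg)\,dt\le CI(g)$. $\square$

Write $\partial_Q$ for the gradient in $\xi_Q$. Since $\partial_Q\log\pi=-\xi_Q+\int u_Q\,d\mu^\xi$, part (b) gives

$$|\partial_Q\log\pi|\le C,\qquad|\partial_Q\log\pi(\xi)-\partial_Q\log\pi(\xi')|\le Ce^{-c\,d(Q,\{\xi\ne\xi'\})}. \tag{3.10}$$

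So $\pi$ is a bounded spin system on the unit lattice with exponentially decaying interactions. We have not yet used (2.3).

## 4. Monotone representation and a local coding

**Proposition 2.** *Assume (2.3), $L\ge L_0$ and $\varepsilon\le\varepsilon_0(L)$. There are independent random variables $U=(U_Q)$, and a function $\xi(U)$ whose law $\pi'$ satisfies $\frac12\le d\pi'/d\pi\le2$, with the following property.*

*For $r\le L/5$ there are $\mathbb D$-valued functions $F_{Q,r}$ of the variables in the ball of radius $r$ around $Q$. Put $\Delta_{Q,r}=|\xi_Q-F_{Q,r}|$. Whenever the balls of radius $r$ around cells $Q_i$ are disjoint,*

$$E\Big[\prod_i(1+\Delta_{Q_i,r})\,\Big|\,U\text{ outside these balls}\Big]\le\prod_i(1+Ce^{-cr}). \tag{4.1}$$

For the lattice XY model, D'Alimonte and Lammers [DL] constructed a coding from the monotone representation of Chayes [Ch]; see also [HS]. We use the same representation. Their exact coalescence is replaced here by a mean square estimate on cluster masses, which is uniform in $\varepsilon$.

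*Truncation.* Put $M=\varepsilon^{-2}$. If the largest value $|u_z|$ exceeds $M$, moving $u_z$ into the unit disc lowers $H$, or $H_\xi$, by at least $c\lambda\varepsilon^2|u_z|^4$. So for fixed $L$ the event $\max|u|>M$ has probability $O(\varepsilon^k)$ for every $k$, and contributes $O(\varepsilon^k)$ to second moments. This holds in every domain, uniformly in $\xi$.

Write $u=x+iy$, and let $\mu'$ be $\mu$ conditioned on $|x|,|y|\le M$ everywhere. For small $\varepsilon$, the law $\pi'$ of $\xi$ under $\mu'$ is then within a factor $2$ of $\pi$.

*Monotonicity.* The density of $\mu$ has the form
$$\exp\Big(\sum_{z\sim z'}(x_zx_{z'}+y_zy_{z'})-\sum_zV(|u_z|^2)\Big),\qquad V\text{ convex}.$$
Put $a=|x|$ and $b=|y|$. Given $a$ and $b$, the signs of $x$ and $y$ are independent Ising models with couplings $a_za_{z'}$ and $b_zb_{z'}$. Let $\omega$ and $\omega'$ be their Fortuin–Kasteleyn edge configurations [Gr].

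Let $\eta=(a,\omega,b,\omega')$, ordered so that $a,\omega$ increase and $b,\omega'$ decrease. Given $\eta$, the signs are independent fair coins, one for each cluster.

Let $D$ be a square. Condition on the moduli outside $D$ and on the edges not touching $D$. The moduli in $D$ then have density proportional to

$$Z_{\rm Is}(a)\,Z'_{\rm Is}(b)\prod_ze^{-V(a_z^2+b_z^2)}, \tag{4.2}$$

where the Ising partition functions carry the wirings prescribed outside.

By Griffiths' inequalities, $\partial\log Z_{\rm Is}/\partial a_z$ increases with every other $a_{z'}$ and with the wiring, and likewise for $Z'_{\rm Is}$ in $b$. By convexity, $\partial_a\partial_bV(a^2+b^2)\ge0$. Holley's criterion therefore applies in our order. The law of one modulus, given any set of others, increases with their values and with the boundary data. Given all the moduli, the same holds for one edge given any set of other edges.

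Under $\mu'$ the largest boundary data correspond to $u=M$ outside $D$. The smallest are their image under $x\leftrightarrow y$.

Attach a uniform variable to each modulus and each edge. Sample all the moduli and then all the edges, in a fixed order, by conditional quantiles. Do this for $\mu'$, obtaining $\eta$. With the same variables, do it in each square for the two extreme boundary conditions, obtaining $\eta_D^\pm$.

Each conditional law used for $\eta$ in $D$ is a mixture of conditional laws in $D$ with various boundary data. By induction along the sampling order,

$$\eta_D^-\le\eta\le\eta_D^+\ \text{ on }D,\qquad\eta_D^+\le\eta_{D'}^+\ \text{ on }D'\subset D. \tag{4.3}$$

The next lemma shows that the extreme states forget their orientation. It is a Ward identity, in the spirit of [AS], applied to the coarse field.

**Lemma 4.** *Let $D$ be a square of radius $r\le L/5$. Let $E^+$ be the untruncated Gibbs expectation with $u=M$ outside $D$. For cells $Q,Q'$ within distance $r/5$ of the center,*
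$$|E^+u_Q|+|E^+(u_Qu_{Q'})|\le Ce^{-cr}, \tag{4.4}$$
*where the product is complex multiplication.*

*Proof.* We may assume $r$ large. Let $D_k$ be the concentric square of radius $kr/5$. Let $O$ be $u_Q$ or $u_Qu_{Q'}$, and let $j=1$ or $2$ be its degree.

Put $F(\xi)=E_\mu[O\,|\,\xi_{D_2}]$, computed on the torus. This function is bounded, and
$$F(e^{i\alpha}\xi)=e^{ij\alpha}F(\xi),\qquad F(\bar\xi)=\overline{F(\xi)}.$$
Both $F$ and $E^+[O\,|\,\xi_{D_2}]$ are averages of fully conditioned expectations whose data agree on $D_2$. By Proposition 1(b), they differ by at most $Ce^{-cr}$. So it suffices to bound $E^+F$, which is real.

Let $\pi^+$ be the law of $\xi$ under $E^+$, and put $\Psi=\log(\pi^+_{D_4}/\pi_{D_4})$. The same argument gives $|\partial_Q\Psi|\le Ce^{-c\,d(Q,D_4^c)}$.

Take $\alpha=1/r$ and $G(\xi)=\exp(\Psi(e^{-i\alpha}\xi)-\Psi(\xi))$. Then $G\le C$. Since $\pi$ is rotation invariant, a change of variables gives

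$$\sin(j\alpha)\,E^+F=E^+[G\operatorname{Im}F]. \tag{4.5}$$

Setting $\xi=0$ on $D_3$ changes $G$ by at most $Ce^{-cr}$. After this change, $G$ and $\operatorname{Im}F$ are independent given $u$. Their conditional means are Lipschitz in each $y_Q$ with constant $C$, since by (3.1) each derivative is a covariance of bounded variables. The conditional mean of $\operatorname{Im}F$ is odd in $y$.

Given $x$, the field $y$ is a symmetric ferromagnet. Newman's inequality therefore bounds (4.5) by
$$Ce^{-cr}+C\sum_{Q\subset D_2}\ \sum_{Q'\subset D_4\setminus D_3}E^+[y_Qy_{Q'}].$$
Given the moduli, $y_zy_{z'}$ has a mean that increases with $b$. By monotonicity in the boundary data, $E^+[y_Qy_{Q'}]\le E^0_D[y_Qy_{Q'}]$. Now apply (2.3). $\square$

For $\varepsilon\le\varepsilon_0(L)$, (4.4) holds also in the truncated model.

*Proof of Proposition 2.* We first assign signs. Attach to each site $z$ a Poisson process of points $(h,t)\in(0,\infty)^2$, each marked with an independent fair sign. An $\omega$-cluster receives the sign of the point with smallest $t$ among those at its sites $z$ with $h\le a_z$. Use independent processes for $y$. This produces a sample $u$ of $\mu'$.

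Next attach to each cell a Poisson process $(\xi_k,t_k)$ on $\mathbb D\times(0,\infty)$. Let $T_Q(a)$ be the point $\xi_k$ that minimizes $t_k/p(\xi_k|a)$. It has law $p(\cdot|a)$. Put $\xi_Q=T_Q(u_Q)$.

The ratio of the two smallest values of $t_k/p(\xi_k|a)$ is uniform on $(0,1)$, and $\log p$ is Lipschitz in $a$. So $T_Q$ is constant on the disc of radius $s$ around a given $a$, except with probability at most $Cs$. Let $U_Q$ collect all the variables attached to $Q$.

Fix $Q$ and $r$. We may assume $r$ large. Let $D$ and $D'$ be the squares around $Q$ of radii $r-1$ and $(r-1)/5$. Write $a^\pm,\omega^\pm$ for the components of $\eta_D^\pm$.

Give the $\omega^+$-clusters contained in $D'$ their signs by the same rule, with $a^+$ in place of $a$. Let $\hat x$ be their total signed mass in $Q$. Define $\hat y$ in the same way from $\eta_D^-$, and put $F_{Q,r}=T_Q(\hat x+i\hat y)$.

By (4.3), each $\omega$-cluster meeting $Q$ either lies in an $\omega^+$-cluster $\mathcal C\subset D'$, or meets $Q$ only in sites joined to $D'^c$ by $\omega^+$. Hence
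$$|x_Q-\hat x|\le\Big|\sum_{\mathcal C}X_{\mathcal C}\Big|+q_\partial,\qquad q_\partial=\int_Qa^+_z1\{z\leftrightarrow D'^c\text{ in }\omega^+\},$$
where $X_{\mathcal C}$ is the contribution of $\mathcal C$ to $\hat x-x_Q$. By the second part of (4.3), $Eq_\partial$ is at most the mean of $x_Q$ in the largest state of $D'$. By Lemma 4 this is at most $Ce^{-cr}$.

Condition on all the uniform variables. The $X_{\mathcal C}$ are then independent and centered, and depend only on the signs and points attached to $D'$.

Fix $\mathcal C$. Let $\mathsf m$ and $q$ be the integrals of $a^+$ over $\mathcal C$ and $\mathcal C\cap Q$. Let $\mathsf m_i$ and $q_i$ be the corresponding integrals of $a$ for the $\omega$-clusters in $\mathcal C$, with $\mathsf m_1$ the largest. Put $p_i=\mathsf m_i/\mathsf m$.

The point that decides the sign of $\mathcal C$ also decides the sign of the $i$-th subcluster with probability $p_i$. Otherwise the two signs are independent. Therefore
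$$EX_{\mathcal C}^2=q^2+\sum_iq_i^2-2q\sum_ip_iq_i\le(q-q_1)^2+2qq_1(1-p_1)+\sum_{i>1}q_i^2.$$
Now $\sum_{i>1}q_i\le q-q_1\le\mathsf m(1-p_1)$ and $\sum p_i^2\le p_1$. So
$$EX_{\mathcal C}^2\le4\mathsf m^2(1-p_1)\le4\Big(\mathsf m^2-\sum_i\mathsf m_i^2\Big).$$
Summing over $\mathcal C$ and using $\eta\ge\eta_D^-$, we get

$$\sum_{\mathcal C}EX_{\mathcal C}^2\le4\mathcal V,\qquad\mathcal V=\iint_{D'\times D'}\Big(a_z^+a_{z'}^+1\{z\overset{\omega^+}{\leftrightarrow}z'\}-a_z^-a_{z'}^-1\{z\overset{\omega^-}{\leftrightarrow}z'\}\Big). \tag{4.6}$$

The two extreme states are exchanged by $x\leftrightarrow y$. So $E\mathcal V$ is the mean, in the largest state, of
$$\Big(\int_{D'}x\Big)^2-\Big(\int_{D'}y\Big)^2=\operatorname{Re}\Big(\int_{D'}u\Big)^2.$$
This has no ultraviolet divergence, and by Lemma 4 its mean is at most $Ce^{-cr}$.

The same estimates hold for $y$. Let $s$ be the sum of the two bounds on $|x_Q-\hat x|$ and $|y_Q-\hat y|$. Then $\Delta_{Q,r}$ is at most $2/\lambda$ times the indicator that $T_Q$ is not constant within distance $s$ of $\hat x+i\hat y$.

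Given the uniform variables, these indicators are independent for disjoint balls, and do not involve the Poisson processes outside. The conditional mean of each is at most $C(\sqrt{\mathcal V}+q_\partial)$ plus the analogous term for $y$. This bound depends only on the uniform variables in its own ball, and has mean at most $Ce^{-cr}$. This proves (4.1). $\square$

## 5. From the coding to strong mixing

**Proposition 3.** *Assume (2.3) and $\varepsilon\le\varepsilon_0(L)$. Then*
$$\operatorname{Ent}_\pi(f^2)\le C\sum_Q\int|\partial_Qf|^2d\pi.$$

We use only (3.10) and Proposition 2, and from now on we denote cells by $z$. By (3.10) and the Holley–Stroock principle, the inequality holds on any set of a bounded number of cells, with any boundary condition. So we may take $L$ large.

We write $f\asymp g$ if $f/g$ lies between two positive constants. Two families of variables are *independent up to a factor $C$* if their joint density, divided by the product of the marginals, lies in $[1/C,C]$.

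Integrating (3.10) along segments shows the following for disjoint sets $I,J$. Given all other variables, $\xi_I$ and $\xi_J$ are independent up to the factor

$$\exp\Big(C\sum_{z\in I}e^{-c\,d(z,J)}\Big). \tag{5.1}$$

The main point is a similar statement without the conditioning. The two sets may touch, provided they move apart at a polynomial rate.

**Lemma 5.** *Let $X,Y$ be disjoint nonempty sets of cells, and let $\rho(z)=d(z,X)+d(z,Y)$. Suppose that*
$$\#\{z:\rho(z)\le k\}\le Kk^8\qquad\text{for all }k\ge1. \tag{5.2}$$
*Then under $\pi$, $\xi_X$ and $\xi_Y$ are independent up to a factor $C(K)$.*

*Proof.* Put $s(z)=d(z,X)/\rho(z)$. Then $|s(z)-s(z')|\le|z-z'|/\rho(z)$. Define the bands
$$B_t=\{|s-\tfrac12|<t\},\qquad0<t\le\tfrac12.$$
Let $\pi^*$ be $\pi$ conditioned on arbitrary values on $X\cup Y$, and put $h(t)=S(\pi^*_{B_t}|\pi_{B_t})$. This function is finite and increasing. We first show that

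$$h(1/4)\le C. \tag{5.3}$$

*Step 1: a transport bound.* Let $\mathbb P$ be the law of $U$. Let $G_j=\{2^j\le\rho<2^{j+1}\}$ and $T_j=\{\rho\ge2^{j-1}\}$. For $z\in G_j$ put $r(z)=r_j=\lfloor2^{j/4}\rfloor$, and write $F_z,\Delta_z$ for $F_{z,r_j},\Delta_{z,r_j}$. For large $j$, the balls of radius $r_j$ around $G_j$ lie in $T_j$.

Order the cells by increasing $\rho$. For a measure $\mathbb Q$ on the noise, the chain rule gives $S(\mathbb Q|\mathbb P)=\sum_zh_z(\mathbb Q)$. Here $h_z\ge0$ is the relative entropy of $U_z$ given the earlier variables.

Split $G_j$ into $Cr_j^2$ classes with disjoint balls. In each class apply (4.1) and the entropy inequality, conditionally on $U$ outside $T_j$. Since $\Delta_z$ is bounded, $\Delta_z\le C\log(1+\Delta_z)$, and we obtain

$$E_{\mathbb Q}\sum_{z\in G_j}\Delta_z\le Cr_j^2\sum_{z\in T_j}h_z(\mathbb Q)+\epsilon_j,\qquad\epsilon_j=C2^{8j}e^{-cr_j}. \tag{5.4}$$

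*Step 2: iteration.* Let $t<t'=t+\delta\le\frac12$. Lift $\pi^*$ to the noise by
$$d\mathbb Q=\frac{d\pi^*_{B_{t'}}}{d\pi'_{B_{t'}}}(\xi(U))\,d\mathbb P.$$
Then $S(\mathbb Q|\mathbb P)\le h(t')+\log2$.

Choose $\sigma$ uniformly in $[t,t']$, and let $\varphi=\log(d\pi^*_{B_\sigma}/d\pi_{B_\sigma})$. Then
$$h(t)\le E_{\mathbb Q}\varphi(\xi),\qquad E_{\mathbb P}e^{\varphi(\xi)}\le2.$$
The logarithmic derivative of either marginal is an average of $\partial_z\log\pi$ over configurations with the same values on $B_\sigma$. So (3.10) gives $|\partial_z\varphi|\le Ce^{-c\,d(z,B_\sigma^c)}$.

Fix a large $k=2^{j_0}$, and let
$$\Sigma=\{z\in B_\sigma:\rho(z)\ge k,\ d(z,B_\sigma^c)\le r(z)\}.$$
Let $\tilde\varphi$ be $\varphi$ with the variables outside $\Sigma$ set to $0$. By (5.2), $|\varphi-\tilde\varphi|\le Ck^8$.

Let $\Sigma^+$ be the union of the balls of radius $r(z)$ around the cells $z\in\Sigma$. If $z\in\Sigma^+$, then $\rho(z)\ge k/2$, and $|s(z)-\frac12|$ is within $C\rho(z)^{-3/4}$ of $\sigma$. Hence

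$$P_\sigma(z\in\Sigma^+)\le C\delta^{-1}\rho(z)^{-3/4}. \tag{5.5}$$

Let $\mathbb Q'$ be the product of the marginal of $\mathbb Q$ on $\Sigma^+$ and of $\mathbb P$ elsewhere. By convexity of relative entropy, $h_z(\mathbb Q')\le h_z(\mathbb Q)1\{z\in\Sigma^+\}$.

The variable $\tilde\varphi(F)$ has the same law under $\mathbb Q$ and $\mathbb Q'$. Replace $\xi$ by $F$, pass from $\mathbb Q$ to $\mathbb Q'$, return to $\xi$, and use the entropy inequality. This gives
$$h(t)\le S(\mathbb Q'|\mathbb P)+C\,(E_{\mathbb Q}+E_{\mathbb Q'})\sum_{z\in\Sigma}\Delta_z+Ck^8.$$

Now average over $\sigma$, using (5.4) and (5.5). The first term is at most $C\delta^{-1}k^{-3/4}S(\mathbb Q|\mathbb P)$. In the second, the cells of $G_j$ contribute at most
$$C\delta^{-1}2^{-3j/4}r_j^2\,S(\mathbb Q|\mathbb P)+C\epsilon_j.$$
For $\mathbb Q$ the small factor comes from $P_\sigma(z\in\Sigma)$. For $\mathbb Q'$ it comes from the bound on $h_z(\mathbb Q')$. Summing over $j\ge j_0$,
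$$h(t)\le C\delta^{-1}k^{-1/4}\big(h(t')+1\big)+Ck^8.$$
Take $k$ to be a large constant times $\delta^{-4}$. Then
$$h(t)\le2^{-33}h(t+\delta)+C\delta^{-32}.$$
Iterating along $t_i=\frac12-2^{-i-2}$ proves (5.3). By convexity, (5.3) holds also when we condition on $X$ alone or on $Y$ alone.

*Step 3: the ratio.* Let $x,y$ be the prescribed values on $X,Y$, and let $R=\pi(x,y)/(\pi(x)\pi(y))$. Fix $0<\alpha<\beta<1$. By (5.1) and (5.2), given the variables in $\{\alpha<s<\beta\}$, the two sides of this set are independent up to a bounded factor.

Put
$$B=\{\tfrac13<s<\tfrac23\},\qquad B'=\{\tfrac13<s<\tfrac25\},\qquad B''=\{\tfrac35<s<\tfrac23\}.$$
Let $f$ be the density of $\pi(\cdot|x)$ with respect to $\pi$ on $B'$, and $g$ that of $\pi(\cdot|y)$ on $B''$. Bayes' rule and the preceding remark give

$$R\,\frac{d\pi^*_B}{d\pi_B}\asymp fg. \tag{5.6}$$

Take logarithms and integrate against $\pi^*$. The entropy inequality gives $\log R\le S(\pi^*_B|\pi_B)+C\le C$.

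For the lower bound, (5.6) gives $R\ge cE_{\mathbb P}[f(\xi)g(\xi)]$. Lift $f\pi$ and $g\pi$ to measures $\mathbb Q_1$ and $\mathbb Q_2$ on the noise, as in Step 2. Let $\mathbb Q_3$ be the product of the marginal of $\mathbb Q_1$ on $\{s<\frac12\}$ and that of $\mathbb Q_2$ on $\{s\ge\frac12\}$. By (5.3), all three have bounded entropy relative to $\mathbb P$.

By (4.1), the event $\Omega=\{\sum_{\rho(z)\ge k}\Delta_z\le1\}$ has $\mathbb P$-probability tending to $1$ as $k\to\infty$. So we can fix a constant $k$ with $\mathbb Q_i(\Omega)\ge0.95$ for $i=1,2,3$.

Let $\hat f$ and $\hat g$ be $f$ and $g$ evaluated at $F_z$ where $\rho(z)\ge k$, and at $0$ elsewhere. For $k$ large, they depend only on the noise in $\{s<\frac12\}$ and in $\{s>\frac12\}$ respectively. Since $\log f$ and $\log g$ are Lipschitz in each variable, $f(\xi)\asymp\hat f$ and $g(\xi)\asymp\hat g$ on $\Omega$.

We have $\mathbb Q_1(f(\xi)<0.1)\le0.1$. Therefore $\mathbb Q_3(\hat f\ge c)=\mathbb Q_1(\hat f\ge c)\ge0.85$, and likewise for $\hat g$. It follows that $\mathbb Q_3(f(\xi)g(\xi)\ge c)\ge\frac12$. As $\mathbb Q_3$ has bounded entropy, this event has $\mathbb P$-probability bounded below. Hence $R\ge c$. $\square$

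We now use that the boundary of a planar rectangle is one dimensional. This is the observation behind the theorem of Martinelli, Olivieri and Schonmann [MOS] for finite spins.

Let $\Lambda=I\times J$. Each factor is either the whole cycle or an interval of length at most $2L/3$. Let $n=|I|\ge|J|$ be large. Cover $I$ by two intervals whose overlap has length about $\sqrt n$ and lies in the middle third of $I$. If $I$ is the cycle, use two arcs of length at most $2L/3$ with two such overlaps. This gives a covering $\Lambda=\Lambda_1\cup\Lambda_2$.

**Lemma 6.** *Given any values outside $\Lambda$, the variables on $\Lambda\setminus\Lambda_1$ and on $\Lambda\setminus\Lambda_2$ are independent up to a factor $1+C\exp(-cn^{1/4})$.*

*Proof.* Put $w=n^{1/4}$. Cut $\Lambda$ into consecutive blocks $C_0,\dots,C_N$, with $N\asymp w$, $C_0=\Lambda\setminus\Lambda_2$ and $C_N=\Lambda\setminus\Lambda_1$. Each intermediate block is a vertical strip of width about $w$, or a pair of such strips if $I$ is the cycle.

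We claim that, given the exterior of $\Lambda$, the variables on $C_{<i}$ and on $C_{>i}$ are independent up to a bounded factor, for $0<i<N$.

Let $\Gamma$ consist of two vertical lines. One runs through the middle of each strip of $C_i$. If $I$ is an interval, the second lies outside $I$ at distance at least $w$. Let
$$E=\{z\notin\Lambda:d(z,\Lambda)<d(z,\Gamma)\}.$$

Consider the cells within distance $k$ of both $\Lambda$ and $\Gamma$. For $k<w/10$, those outside $C_i$ lie within $Ck$ of one of at most four points, where $\Gamma$ crosses the top or bottom of $\Lambda$. For $k\ge w/10$, there are at most $C(n+k)^2\le Ck^8$ of them. This has two consequences.

First, $\sum_{z\notin\Lambda\cup E}e^{-c\,d(z,\Lambda)}\le C$. By (5.1), conditioning only on $E$, instead of on the whole exterior, changes the law on $\Lambda$ by a bounded factor.

Second, let $X$ and $Y$ be the parts of $(\Lambda\setminus C_i)\cup E$ on the two sides of $\Gamma$. If $\rho(z)\le k$, then $z$ is within $k$ of a cell of $X$ that is within $k$ of both $\Gamma$ and $\Lambda$. So (5.2) holds. By Lemma 5, the density on $X\cup Y$ factorizes up to a bounded factor, and this persists after conditioning on $E$. The claim follows.

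Now work given the exterior, and fix the values on $C_0$. The ratios
$$R_i=\frac{\pi(\xi_{C_0}\,|\,\xi_{C_{>i}})}{\pi(\xi_{C_0})}$$
have mean $1$ and are bounded for $i\ge1$. They satisfy $R_{i+2}=E[R_i\,|\,\xi_{C_{>i+2}}]$.

By (5.1), $R_i$ is within $Ce^{-cw}$ of a function of $\xi_{C_{i+1}}$ alone. By the claim, the law of $\xi_{C_{i+1}}$ given $\xi_{C_{>i+2}}$ is at least $c$ times its marginal. Hence
$$\operatorname{osc}R_{i+2}\le(1-c)\operatorname{osc}R_i+Ce^{-cw}.$$
Iterating gives $|R_{N-1}-1|\le Ce^{-cw}$. $\square$

*Proof of Proposition 3.* We follow the recursion of [Ce]. Let $\alpha(\Lambda)$ be the best logarithmic Sobolev constant on $\Lambda$ that is valid for all exterior values.

By Lemma 6 and the two block inequality in the Appendix, the entropy on $\Lambda$ is at most $1+C\exp(-cn^{1/4})$ times the sum of the mean conditional entropies on $\Lambda_1$ and $\Lambda_2$. Applying this once in each direction reduces the torus to rectangles, at the cost of a constant factor.

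For a rectangle with longer side $n$, average over about $\sqrt n/6$ coverings with disjoint overlaps. This gives
$$\alpha(\Lambda)\le(1+Cn^{-1/2})\max_{\Lambda'}\alpha(\Lambda'),$$
where in $\Lambda'$ that side has length at most $2n/3$. Every two steps reduce the longer side by a factor $2/3$, so the product of the factors is bounded. The recursion ends at rectangles of bounded size. $\square$

## 6. Exponential approach to equilibrium

*Proof of the Theorem.* (i) implies (ii). We use the two scale decomposition of entropy, cf. [GOVW]. With $g(\xi)=\int f^2d\mu^\xi$,
$$\operatorname{Ent}_\mu(f^2)=\int\operatorname{Ent}_{\mu^\xi}(f^2)\,d\pi+\operatorname{Ent}_\pi(g).$$
By (3.2), $\partial_Qg=\operatorname{Cov}_{\mu^\xi}(f^2,u_Q)$.

If $\sum|t_Q|^2=1$, the function $\sum t_Q\cdot u_Q$ is $1$-Lipschitz on $L^2$. By Proposition 1(a) and Herbst's argument, it is sub-Gaussian under $\mu^\xi$ with a uniform constant. The entropy inequality then gives
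$$\sum_Q|\partial_Qg|^2\le Cg\operatorname{Ent}_{\mu^\xi}(f^2).$$
Apply Proposition 3 to $\sqrt g$, and then Proposition 1(a). We obtain
$$\operatorname{Ent}_\mu(f^2)\le C\int\operatorname{Ent}_{\mu^\xi}(f^2)\,d\pi\le C\int\|\partial f\|^2d\mu.$$

(ii) implies (iii). Inequality (2.4) implies the Poincaré inequality with gap $c$. The generator of (2.2) is the sum of $\nu$ times the reversible Langevin generator and the Hamiltonian vector field.

The Hamiltonian flow is global and preserves $\mu$, so it acts isometrically on $L^2(\mu)$. In time $h$, the reversible part contracts functions of mean zero by $e^{-c\nu h}$. Alternate the two evolutions with step $h$. Equation (2.2) is finite dimensional, with smooth coefficients and no explosion, so this scheme converges in law as $h\to0$. This gives (2.5).

(iii) implies (i). Differentiating (2.5) at $t=0$ gives $\operatorname{Var}_\mu f\le c^{-1}\int\|\partial f\|^2d\mu$. Let $T_t$ now denote the reversible semi-group of $H$. Then
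$$E_\mu[x_Qx_{Q'}]=E_\mu[x_Q\,T_sx_{Q'}]+\int_0^sE_\mu\langle\partial x_Q,\partial T_tx_{Q'}\rangle\,dt.$$
The first term is at most $Ce^{-cs}$. Iterating the last statement of Lemma 3, we bound the integrand by $\exp(C(1+t)-\gamma|Q-Q'|/2)$.

Take $s$ to be a small multiple of $|Q-Q'|$. This gives exponential decay on the torus, uniformly in $L$. By Ginibre's inequality, $E^0_D[u_Q\cdot u_{Q'}]\le E_\mu[u_Q\cdot u_{Q'}]$ when $L$ is large. This proves (2.3). $\square$

*Proof of the Corollary.* Use the same splitting. The Hamiltonian steps preserve relative entropy. By (2.4), each reversible step contracts it by $e^{-2c\nu h}$. Relative entropy is lower semi-continuous under convergence in law. $\square$

## 7. The limit $\varepsilon\to0$

In the massive phase, (2.4) bounds the covariance of $u$ by $c^{-1}$ as an operator on $L^2$. So the measures are tight in local Sobolev spaces of negative order.

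For smooth bounded functions of finitely many smeared fields, both sides of (2.4) pass to weak limits. The continuum complex $\varphi^4_2$ measure on every torus therefore satisfies (2.4) with the same constant $c$. So does every limit point of these measures as $L\to\infty$.

We have not tracked how $c$ depends on the correlation length, and the proof says nothing about the rate of relaxation at or beyond the transition. It is also specific to the cubic equation in two dimensions. For higher powers, Wick ordering destroys the convexity of $V$ used in sect. 4. In $d=3$, both the logarithmic bound of Lemma 2 and the boundary argument of Lemma 6 would have to be replaced.

## 8. Appendix: Standard estimates

*The moments of (3.5).* Let $X$ be a component of $Z^{:k:}$ or of $Z^{:k:}-Z_\sigma^{:k:}$. Use
$$X=e^{\delta^4\Delta}X-\int_0^{\delta^4}\Delta e^{s\Delta}X\,ds$$
and sum by parts. This bounds $[X]_Q$ by a constant times
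$$\sup_{s\le1}\ \sup_{Q^*}\big(s^{1/4}|e^{s\Delta}X|+s^{3/4}|\nabla e^{s\Delta}X|\big).$$
If $K$ is the covariance kernel of $X$, then at each point
$$E|e^{s\Delta}X|^2+sE|\nabla e^{s\Delta}X|^2\le Cs^{-1/4}\|K\|_{L^4}.$$

The Green function $G$ of $1-\Delta$ is bounded in every $L^p$, $p<\infty$, uniformly in $\varepsilon$ and $L$. The Hausdorff–Young inequality gives $\|G-e^{\sigma^2\Delta}G\|_{L^8}\le C\sigma^{1/4}$. By Wick's rule, $\|K\|_{L^4}\le C$ for the Wick powers, and $\|K\|_{L^4}\le C\sigma^{1/4}$ for the differences.

All moments in a fixed Wiener chaos are comparable. The spare factor $s^{1/8}$ pays for the supremum over $Q^*$ and $s$, by the usual Besov embedding [DD, MW]. So every moment norm of $[X]_Q$ is $O(1)$ in the first case and $O(\sigma^{1/8})$ in the second. Summing over dyadic $\sigma$ proves the assertion.

*Inequalities used in the text.*

1. Entropy inequality: $E_{\mathbb Q}\varphi\le S(\mathbb Q|\mathbb P)+\log E_{\mathbb P}e^\varphi$. In particular, $\mathbb Q(\Omega)\log(1/\mathbb P(\Omega))\le S(\mathbb Q|\mathbb P)+\log2$.

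2. Holley–Stroock and Herbst [BGL]. Multiplying a measure by $e^\varphi$ changes its logarithmic Sobolev constant by at most the factor $e^{\operatorname{osc}\varphi}$. Under (2.4), a centered $1$-Lipschitz function $f$ satisfies $Ee^{tf}\le e^{t^2/2c}$.

3. Holley's criterion [KR, Gr]. If two densities on a product of totally ordered sets satisfy $p_1(a\wedge b)\,p_2(a\vee b)\ge p_1(a)\,p_2(b)$, then so do their marginals, and $p_2$ dominates $p_1$ stochastically.

4. Ginibre [Gi]. For a two-component ferromagnet with rotation invariant single site measures, $E[u_z\cdot u_{z'}]$ is nonnegative. It increases with each pair coupling and with the coefficient of each $|u_{z''}|^2$ in the logarithm of the density.

5. Newman [N]. Let the variables $Y_i$ be positively associated, with $|\partial_iF|\le a_i$ and $|\partial_iG|\le b_i$. Then $|\operatorname{Cov}(F,G)|\le\sum_{i,j}a_ib_j\operatorname{Cov}(Y_i,Y_j)$.

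6. Two block inequality [Ce]. If two $\sigma$-algebras $\mathcal F_1,\mathcal F_2$ are independent up to a factor $1+\delta$, with $\delta$ small, then
$$\operatorname{Ent}g\le(1+C\delta)\big(E\operatorname{Ent}(g|\mathcal F_1)+E\operatorname{Ent}(g|\mathcal F_2)\big).$$
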